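\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmq}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\fj}{\mathfrak j}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Generic growth for the energy supercritical NLS]{Generic polynomial growth or blow-up for the energy supercritical NLS on the unit ball of $\R^3$ and on $\T^3$}
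\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the defocusing nonlinear Schr\"odinger equation with any odd power $2q+1\ge7$, either on the unit ball of $\R^3$ with radial data or on $\T^3$ without symmetry. We prove that a Baire generic datum in the critical Sobolev space launches a solution that either blows up in finite time or has critical norm exceeding a fixed power of $t$ along a sequence of times. More precisely, every global solution is unstable: a perturbation of size $\delta$ can be amplified by any factor $G$ within time $(G^{C}/\delta)^{2q}$. The growth comes from a scale invariant solution of the resonant equation whose amplitude becomes infinite in finite time. This mechanism is absent at the energy critical power.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $q\ge3$ be an integer. We study
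\begin{equation}\label{NLS}
\partial_tu=i(\Delta u-|u|^{2q}u),\qquad u(0)=u_0,
\end{equation}
on a domain $\Theta$ of one of the following two kinds:
\begin{enumerate}
\item the unit ball of $\R^3$, with radial data and the Dirichlet condition;
\item the torus $\T^3=(\R/2\pi\Z)^3$, with no symmetry assumption.
\end{enumerate}
The scaling exponent is
\[
s_c=\frac32-\frac1q>1,
\]
so \eqref{NLS} is energy supercritical. It is locally well-posed in $H^{s_c}(\Theta)$ (see Proposition \ref{prop LWP}), and we write $T^*(u_0)\in(0,\infty]$ for the maximal time of existence.

Sy \cite{Sy} on the torus, and Sy and Yu \cite{SY} on the ball, constructed invariant measures for \eqref{NLS} such that almost every solution is global. On the ensembles of \cite[Theorem 1.1]{SY}, a Sobolev norm stronger than $H^{s_c}$ is bounded by $C\xi(\ln(1+t))$, where $\xi$ can grow as slowly as one wishes. These measures are obtained by compactness, and little is known about their supports. This leaves two questions.
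\begin{enumerate}
\item Is slow growth the typical behavior of solutions of \eqref{NLS}?
\item Is there even one solution near which slow growth is stable?
\end{enumerate}
We show that in the critical space, with ``typical'' understood in the sense of Baire, both answers are negative.

\subsection{History and related works}
\subsubsection{The energy supercritical problem}
Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} discovered that defocusing supercritical equations can blow up from smooth data in dimensions $d\ge5$. Buck, Carballeira, G\'omez-Serrano and Shi \cite{BCGS} recently obtained blow-up on $\R^3$ for the power $27$. On $\T^{12}$, with a large odd power, an open set of blow-up data is constructed in \cite{OAI}. These works describe particular solutions and their neighborhoods. They do not address the behavior of a typical datum in the whole phase space.

On $\R^3$, data that are small in the critical space give global solutions that stay small. On tori, the critical local theory is due to Herr, Tataru and Tzvetkov \cite{HTT}, Wang \cite{Wang}, and Killip and Vi\c san \cite{KV}. For radial data on the ball, the subcritical local theory is due to Anton \cite{An} for $q=1$ and to Sy and Yu \cite{SY} for general $q$.

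\subsubsection{Growth of Sobolev norms}
Bourgain \cite{B00} asked whether a defocusing equation on a compact domain can have orbits that are unbounded in $H^s$, $s>1$. Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} obtained arbitrarily large finite growth from small data for the cubic equation on $\T^2$, and raised the further question whether unbounded growth is generic. Their result was made quantitative in \cite{GK} and extended to higher powers in \cite{GHP}. Unbounded orbits were constructed on $\R\times\T^2$ in \cite{HPTV}, and very recently for the cubic equation on $\T^2$ by Chen \cite{Chen}.

Hani \cite{Hani} observed that generic unboundedness follows, by a Baire argument, if arbitrarily small perturbations of a dense set of solutions can become arbitrarily large. Such instability has been established near special solutions: plane waves \cite{Hani} and finite gap tori \cite{GHHMP} of the cubic equation on $\T^2$, in $H^s$ with $0<s<1$. We prove it for \eqref{NLS} near every global solution.

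\subsection{Main results}
\subsubsection{Statements of the main results}
Both theorems hold for every integer $q\ge3$ and for both choices of $\Theta$.

\begin{thm}[Generic growth]\label{thm1}
There exist $\kappa=\kappa(q)>0$ and a residual subset $\mathcal G$ of $H^{s_c}(\Theta)$ such that for every $u_0\in\mathcal G$,
\[
\text{either}\quad T^*(u_0)<\infty\qquad\text{or}\qquad \limsup_{t\to\infty}\,t^{-\kappa}\|u(t)\|_{H^{s_c}}=\infty .
\]
\end{thm}

\begin{thm}[Instability of every solution]\label{thm2}
There is $C_0=C_0(q)$ such that for all $\delta\in(0,1]$ and $G\ge2$ there is a time
\[
T\le (G^{C_0}/\delta)^{2q}
\]
with the following property. For every $H^{s_c}$ solution $U$ of \eqref{NLS} on $[0,T]$ there is a finite linear combination $f$ of eigenfunctions of $\Delta$, with $\|f\|_{H^{s_c}}\le\delta$, such that the solution $u$ with datum $U(0)+f$ exists on $[0,T]$ and
\[
\|u(T)\|_{H^{s_c}}\ge G\delta,\qquad \|u(T)-U(T)\|_{H^{s_c}}\ge G\delta .
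\]
For any fixed $\sigma<s_c$, the norm $\|f\|_{H^\sigma}$ can be taken arbitrarily small.
\end{thm}

\begin{cor}\label{cor}
Let $O\subset H^{s_c}(\Theta)$ be open and nonempty. Then either $O$ contains a nonempty open set of data that blow up in finite time, or a residual subset of $O$ consists of data whose solutions are global and satisfy $\limsup_{t\to\infty}t^{-\kappa}\|u(t)\|_{H^{s_c}}=\infty$.
\end{cor}

\begin{rmq}
\begin{enumerate}
\item The time $T$ does not depend on $U$. Its dependence on $\delta$ is optimal: by the estimates of Section \ref{sec LWP}, a solution with datum of small size $\delta$ remains of size $O(\delta)$ for $t\le c\delta^{-2q}$.
\item On $\T^3$, the case $U=0$ without this time bound follows from \cite{GHP}, using solutions that depend on two variables. That construction relies on resonances in $\Z^2$ and has no radial counterpart.
\end{enumerate}
\end{rmq}

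\subsubsection{Discussion on the setting}
Our results have two limitations. First, we do not decide between the two alternatives in Theorem \ref{thm1}. By Corollary \ref{cor}, generic global growth can fail only where blow-up is stable.

Second, we work at the critical regularity, and we do not treat the spaces $H^\sigma$, $\sigma>s_c$. At the critical regularity the time needed for growth is independent of the frequency of the perturbation. We can therefore send that frequency to infinity on a fixed time interval, and we need no information on the long time behavior of $U$.

\subsubsection{Outline of the proofs}
The linear flow is periodic in time, so a wave packet concentrated at a point refocuses there in every period. If the packet is small, its slow evolution is governed by the time average $\cR$ of the nonlinearity. At high frequencies, $\cR$ factors into an arithmetic part and a Euclidean part $\cT$. Continuous resonant equations of this kind were introduced by Faou, Germain and Hani \cite{FGH} and by Buckmaster, Germain, Hani and Shatah \cite{BGHS}.

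The operator $\cT$ is scale invariant. As in the Kolmogorov--Zakharov theory \cite{ZLF}, this suggests testing it on power laws. We take $h(k)=k^{-s_c-1/2+2i\beta}$, which has the same critical norm on every dyadic block, and find $\cT(h)=\Gamma h$. The key point is that $\Gamma$ is \emph{not real}. For large $\beta$ its imaginary part is, to leading order, a positive multiple of
\[
s_c(s_c-1).
\]
This factor vanishes exactly when the critical norm is at the level of the mass or the energy. The resonant equation thus has solutions $\zeta(\tau)h$ with $|\zeta|\to\infty$ in finite time.

We truncate $h$ to $L$ dyadic blocks with a slowly varying envelope. The interaction is local in frequency, so the truncation error is a negative power of $L$. While the amplitude grows by a factor $G$, errors grow only by a power of $G$. Hence it suffices to take $L$ equal to a large power of $G$. Finally, we show that an arbitrary background solution changes such a packet only by a phase, in the limit of infinite frequency.

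\subsection{Organization of the paper}
Section \ref{sec prelim} fixes the notation. Section \ref{sec LWP} contains the multilinear estimates and the local theory. The resonant equation is studied in Section \ref{sec res}, and growth from small data is proved in Section \ref{sec growth}. In Section \ref{sec generic} we add the background and prove the main results. Appendix \ref{app A} states the results that we quote, and Appendix \ref{app B} determines the sign of $\im\Gamma$.

\section{Preliminaries}\label{sec prelim}
\subsection{Notation}
We write
\[
s=s_c,\qquad p=2q+1,\qquad \cD=i\partial_t+\Delta,\qquad \cN(u)=|u|^{2q}u,\qquad \la x\ra=\max(1,|x|),
\]
so that \eqref{NLS} reads $\cD u=\cN(u)$. Unless stated otherwise, implicit constants depend only on $q$. The letter $\nu$ denotes a small positive exponent depending on $q$, which may be decreased finitely many times.

We rescale the ball to have radius $\pi$, and equip it with the measure $r^2dr$. The torus carries the normalized measure. An orthonormal basis of eigenfunctions is
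\[
e_n=\sqrt{2/\pi}\,\frac{\sin nr}{r}\quad(n\ge1)\quad\text{on the ball},\qquad e_n=e^{in\cdot x}\quad(n\in\Z^3)\quad\text{on the torus}.
\]
In both cases $-\Delta e_n=|n|^2e_n$, and so $e^{2\pi i\Delta}=\mathrm{Id}$. We define the shifts $S_me_n=e_{n+m}$. On the ball $m\in\Z$, with the convention $e_{-n}=-e_n$.

\subsection{Function spaces}
For dyadic $N\ge1$, let $P_N$ be the projection on the block $N\le\la n\ra<2N$. Set
\[
\|f\|_{H^s}^2=\sum_NN^{2s}\|P_Nf\|_{L^2}^2,\qquad \|f\|_B=\sup_NN^s\|P_Nf\|_{L^2}.
\]
The rescaling of the ball and this choice of norm only affect the constant $C_0$ in Theorem \ref{thm2}. On a time interval $I$ with $|I|\le2\pi$ we define
\[
\|u\|_N=N^s\big(\|P_Nu\|_{L^\infty_tL^2_x}+\|\cD P_Nu\|_{L^1_tL^2_x}\big),\qquad \|F\|_N^*=N^s\|P_NF\|_{L^1_tL^2_x}.
\]
For $a\in\{2,\infty\}$, the norms of $X^a$ and $Y^a$ are the $\ell^a$ norms in $N$ of $\|u\|_N$ and $\|F\|^*_N$. Duhamel's formula gives, for $t_0\in I$,
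\begin{equation}\label{Duh}
\|u\|_N\le N^s\|P_Nu(t_0)\|_{L^2}+2\|\cD u\|_N^*.
\end{equation}
By a solution of \eqref{NLS} we mean one that belongs to $X^2$ locally in time. Solutions are continuous with values in $H^s$.

\section{Local well-posedness with the critical regularity}\label{sec LWP}
\subsection{Multilinear estimates}
\begin{lem}\label{lem bil}
Let $4<\rho<\infty$ and $N_1\ge N_2$. Let $u_j=e^{it\Delta}f_j$, with $f_j=P_{N_j}f_j$ and $\|f_j\|_{L^2}=1$. There is $\nu_\rho>0$ such that, on $[0,2\pi]$,
\[
\|u_2\|_{L^\rho_tL^\infty_x}\lesssim_\rho N_2^{\frac32-\frac2\rho},\qquad
\|u_1u_2\|_{L^\rho_tL^2_x}\lesssim_\rho N_2^{\frac32-\frac2\rho}\Big(\frac{N_2}{N_1}+\frac1{N_2}\Big)^{\nu_\rho}.
\]
One may replace $u_j$ by $S_mu_j$ if $|m|\le N_j/2$. On the ball, one may also apply $N_j^{-1}\partial_r$ or $N_j^{-2}\Delta$ to these functions.
\end{lem}

\begin{proof}
\emph{The torus.} Here $|S_mu_j|=|u_j|$. The first bound follows from Theorem \ref{thm Str} and Bernstein's inequality.

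For the second we use the slab decomposition of \cite{HTT}, and we may assume $N_1\gg N_2$. Split the spectrum of $f_1$ into cubes of side $N_2$. Split each cube into slabs of thickness $M=\max(1,N_2^2/N_1)$, orthogonal to its center. The corresponding pieces of $u_1u_2$ are almost orthogonal in $L^2_{t,x}$, because their space-time spectra have bounded overlap.

A slab contains $O(MN_2^2)$ lattice points. Interpolate the resulting $L^\infty$ bound with the $L^{7/2}$ Strichartz estimate, which holds on any cube by Galilean invariance. This gives the constant $N_2^{1/4}(M/N_2)^{1/16}$ for the $L^4_{t,x}$ estimate on a slab. Hence $\|u_1u_2\|_{L^2_{t,x}}\lesssim N_2^{1/2}(M/N_2)^{1/16}$. It remains to interpolate with $\|u_1u_2\|_{L^\infty_tL^2_x}\lesssim N_2^{3/2}$.

\emph{The ball.} Each function in the statement is bounded in $L^\infty_tL^2_x$ and has the form
\[
\sum_{n\sim N}c_ne^{-in^2t}E_n(r),\qquad \sum|c_n|^2\lesssim1,\qquad |\partial_r^aE_n|\lesssim N^{1+a}\la Nr\ra^{-1}\quad(a=0,1).
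\]
Put $N=N_2$. For fixed $r$, Theorem \ref{thm sq} gives $\|u_2(\cdot,r)\|_{L^\rho_t}\lesssim N^{3/2-2/\rho}\la Nr\ra^{-1}$. The same bound holds after applying $N^{-2}\partial_t$, $N^{-1}\partial_r$, or both.

Divide $[0,2\pi]$ into intervals $J$ of length $2\pi N^{-2}$, and let $m_J=\sup_{t\in J,\,r}\la Nr\ra^{2/3}|u_2|$. Apply Sobolev's inequality on the cells $J\times[k/N,(k+1)/N]$ and sum over $k$. Since $\sum_k\la k\ra^{-\rho/3}<\infty$, we get
\[
\Big(\sum_J|J|\,m_J^\rho\Big)^{1/\rho}\lesssim N^{\frac32-\frac2\rho}.
\]
This proves the first bound.

The time frequencies of $u_1$ are separated by at least $N_1$. So \eqref{MV} gives $\int_J|ru_1|^2dt\lesssim|J|+N_1^{-1}$ for every $r$. Multiplying by $\la Nr\ra^{-4/3}$ and integrating in $r$, we obtain
\[
\int_J\|\la Nr\ra^{-2/3}u_1\|_{L^2}^2\,dt\lesssim|J|\Big(\frac1N+\frac N{N_1}\Big).
\]
As $\|u_1(t)\|_{L^2}\lesssim1$, the same holds with the exponent $2$ replaced by $\rho$. Multiply by $m_J^\rho$ and sum over $J$.
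\end{proof}

\begin{prop}\label{prop multi}
Let $N_1\ge\dots\ge N_p$, and let $F$ be the product of the functions $P_{N_j}u_j$, some of which may be conjugated. Then $\|F\|^*_{N_0}\lesssim\omega\prod_j\|u_j\|_{N_j}$, where
\[
\omega=\Big[\min\Big(\frac{N_0}{N_1},\frac{N_1}{N_0}\Big)\,\frac{N_p}{N_2}\,\Big(\frac{N_2}{N_1}+\frac1{N_2}\Big)\min(1,N_p^2|I|)\Big]^\nu.
\]
The estimate still holds if factors are multiplied by functions of $t$ bounded by $1$, or replaced by $S_mP_{N_j}u_j$ with $|m|\le N_j/2$.
\end{prop}

\begin{proof}
By Duhamel's formula and Minkowski's inequality, we may assume that the factors are free waves with unit $L^2$ norm. Choose $1/\rho_2=\frac1{2q}+\frac1{10q}$, $1/\rho_p=\frac1{2q}-\frac1{10q}$, and $\rho_j=2q$ for $2<j<p$. All these exponents exceed $4$, and H\"older's inequality gives
\[
\|F\|_{L^1_tL^2_x}\le\|u_1u_2\|_{L^{\rho_2}_tL^2_x}\prod_{j\ge3}\|u_j\|_{L_t^{\rho_j}L_x^\infty}.
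\]
We apply Lemma \ref{lem bil}, and for $j=p$ also the bound $|I|^{1/\rho_p}N_p^{3/2}$. Since $s=\frac32-\frac2{2q}$, this yields
\[
\|F\|_{L^1_tL^2_x}\lesssim\Big[\frac{N_p}{N_2}\Big(\frac{N_2}{N_1}+\frac1{N_2}\Big)\min(1,N_p^2|I|)\Big]^\nu\prod_{j\ge2}N_j^s .
\]
This suffices when $N_0\lesssim N_1$. If $N_0\gg N_1$, then $P_{N_0}F=0$ on the torus. On the ball, $F$ vanishes on the boundary, so $\|P_{N_0}F\|_{L^2}\le N_0^{-2}\|\Delta F\|_{L^2}$. By the last sentence of Lemma \ref{lem bil}, $N_1^{-2}\Delta F$ obeys the same estimate as $F$. We gain the factor $(N_1/N_0)^{2-s}$.
\end{proof}

\begin{rmq}\label{rmq Euclid}
The proof for the ball also applies to radial free waves on $\R\times\R^3$, with $N_j\in2^\Z$. Theorem \ref{thm sq} and \eqref{MV} are then replaced by the Hausdorff--Young and Plancherel inequalities in $t$. The term $1/N_2$ and the factor involving $I$ disappear from $\omega$.
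\end{rmq}

\subsection{Nonlinear estimates}
Summing geometric series in Proposition \ref{prop multi} gives the following.

\begin{cor}\label{cor nl}
Let $F$ be the product of $u_1,\dots,u_p$, some of which may be conjugated.
\begin{enumerate}
\item[(a)] We have
\[
\|F\|_{N_0}^*\lesssim\sum_{j=1}^p\sum_N\min\Big(\frac N{N_0},\frac{N_0}N\Big)^\nu\|u_j\|_N\prod_{i\ne j}\|u_i\|_{X^\infty}.
\]
In particular, $\|F\|_{Y^\infty}\lesssim\prod_j\|u_j\|_{X^\infty}$.
\item[(b)] If one factor contains only blocks $N\le M$, the bounds in {\rm(a)} improve by $(M^2|I|)^\nu$. If, in addition, two other factors contain only blocks $N\ge M'$, they improve by $(M/M')^\nu$.
\item[(c)] If all factors contain only blocks $N\ge M$, the terms in which some $N_j$ lies outside $[N_0/R,RN_0]$ contribute $O\big((R^{-\nu}+M^{-\nu})\prod_j\|u_j\|_{X^\infty}\big)$ to $\|F\|^*_{N_0}$.
\end{enumerate}
\end{cor}

\subsection{Local well-posedness}
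The resonant part of the nonlinearity is
\[
\cR(f)=\frac1{2\pi}\int_0^{2\pi}e^{-it\Delta}\cN(e^{it\Delta}f)\,dt .
\]
Corollary \ref{cor nl}(a) shows that
\begin{equation}\label{RLip}
\|\cR(f)-\cR(g)\|_B\lesssim(\|f\|_B+\|g\|_B)^{2q}\|f-g\|_B .
\end{equation}

\begin{prop}\label{prop LWP}
There is $\ep_0>0$ with the following properties. Let $u_0\in H^s$.
\begin{enumerate}
\item If $\|u_0\|_B\le A$ and $\|P_{>M}u_0\|_B\le\ep_0$, then \eqref{NLS} has a solution on an interval whose length depends only on $M$ and $A$.
\item There is a unique maximal solution. For every $T$, the set $\{T^*>T\}$ is open in $H^s$, and $u_0\mapsto u(T)$ is continuous on it.
\item If $\|u_0\|_B\le\ep_0$, the solution exists on $[0,2\pi]$, satisfies $\|u\|_{X^\infty}\le2\|u_0\|_B$, and
\begin{equation}\label{period}
\|u(2\pi)-u_0+2\pi i\,\cR(u_0)\|_B\lesssim\|u_0\|_B^{4q+1}.
\end{equation}
Moreover, for $w(N)=\min(1,(N/K)^{\nu/2})$ and any $K\ge1$,
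\begin{equation}\label{weight}
\sup_N\frac{\|u\|_N}{w(N)}\le2\sup_N\frac{N^s\|P_Nu_0\|_{L^2}}{w(N)}.
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
Suppose that each of $u,u'$ is the sum of two parts: one with blocks $N\le M$ and $X^\infty$ norm at most $A$, and one with $X^\infty$ norm at most $10\ep_0$. Expand $\cN(u)-\cN(u')$ into products. In each product, either all the factors other than $u-u'$ are small, or Corollary \ref{cor nl}(b) applies. So if $\ep_0$ is small and $|I|\le\tau(M,A)$, then
\begin{equation}\label{contr}
\|\cN(u)-\cN(u')\|_{Y^\infty}\le\tfrac14\|u-u'\|_{X^\infty}.
\end{equation}
In the same way, $\|\cN(u)\|_{Y^\infty}\le\ep_0/2$. By \eqref{Duh}, the Duhamel map is a contraction on the ball of radius $2\ep_0$ in $X^\infty$ centered at $e^{it\Delta}P_{\le M}u_0$.

Schur's test in Corollary \ref{cor nl}(a) also gives
\begin{align*}
\|\cN(u)\|_{Y^2}&\le\tfrac14\|u\|_{X^2}+C(M,A),\\
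\|\cN(u)-\cN(u')\|_{Y^2}&\le\tfrac14\|u-u'\|_{X^2}+C'\|u-u'\|_{X^\infty},
\end{align*}
where $C'$ depends on the $X^2$ norms of $u$ and $u'$. Thus the Picard iterates are bounded in $X^2$, and the solution depends on $u_0\in H^s$ in a locally Lipschitz way. Every function in $X^2$ admits a decomposition as above, so \eqref{contr} gives uniqueness. This proves (1) and (2).

For (3), no low frequency part is needed, and we may take $|I|=2\pi$. Then $\|u-e^{it\Delta}u_0\|_{X^\infty}\lesssim\|u_0\|_B^p$, and inserting this in Duhamel's formula gives \eqref{period}. Finally, \eqref{weight} follows from \eqref{Duh} and Corollary \ref{cor nl}(a), because $\sum_N\min(N/N_0,N_0/N)^\nu w(N)\lesssim w(N_0)$.
\end{proof}

\section{A growing solution of the resonant equation}\label{sec res}
\subsection{The Euclidean operator}
For $\psi\in C_c^\infty(0,\infty)$, define
\begin{align*}
u_\psi(t,r)&=\sqrt{2/\pi}\int_0^\infty\psi(k)e^{-ik^2t}\frac{\sin kr}r\,dk,\\
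\cT(\psi)(k)&=\sqrt{2/\pi}\int_\R\int_0^\infty e^{ik^2t}\cN(u_\psi)(t,r)\frac{\sin kr}r\,r^2\,dr\,dt .
\end{align*}
Here $u_\psi$ is a radial free wave on $\R^3$. Fix a smooth function $\eta$ with $0\le\eta\le1$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $\beta>0$ and dyadic $R\ge2$, set
\[
h(k)=k^{-s-\frac12+2i\beta},\qquad \eta_R(k)=\eta(k/R)-\eta(Rk).
\]
We have $N^s\|h\|_{L^2(N,2N)}\sim1$ for all $N$, uniformly in $\beta$. By Remark \ref{rmq Euclid}, $\cT(\eta_Rh)$ converges in $L^2_{loc}(0,\infty)$ as $R\to\infty$. The limit is the same for every dilate of $\eta_R$.

The operator $\cT$ commutes with multiplication by unimodular constants and with the dilations $\psi\mapsto a^{s+1/2}\psi(a\,\cdot)$. These dilations multiply $h$ by unimodular constants. Hence the limit divided by $h$ is dilation invariant, and is therefore a constant $\Gamma=\Gamma(\beta)$. Remark \ref{rmq Euclid} also gives the rate
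\begin{equation}\label{Gamma}
\|\cT(\eta_Rh)-\Gamma h\|_{L^2(1,2)}\lesssim R^{-\nu},\qquad\text{uniformly in }\beta .
\end{equation}

\begin{lem}\label{lem Gamma}
If $\beta$ is sufficiently large, then $\im\Gamma>0$.
\end{lem}

The proof is a stationary phase computation, given in Appendix \ref{app B}. We fix such a $\beta$, depending only on $q$.

\subsection{The arithmetic factor}
Consider the formal series
\[
H=\sum_{n\ne0}\frac{h(|n|)}{|n|}e_n\quad\text{on the torus},\qquad H=\sum_{n\ge1}h(n)\varphi(n)e_n\quad\text{on the ball},
\]
where $\varphi$ is a periodic sequence such that $|\varphi|^2$ has mean $1$. In both cases $N^s\|P_NH\|_{L^2}$ tends to a positive constant as $N\to\infty$, and this constant does not depend on $\varphi$. Let $H^{N,R}$ be obtained from $H$ by multiplying the $n$th coefficient by $\eta_R(|n|/N)$.

\begin{prop}\label{prop eigen}
There is $\mu>0$, depending only on $q$ and $\Theta$, with the following property. For every $L\ge1$ one can choose $\varphi$ (in the case of the ball) so that, for all dyadic $R\ge2$,
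\[
\limsup_{N\to\infty}N^s\big\|P_N\big(\cR(H^{N,R})-\mu\Gamma H\big)\big\|_{L^2}\lesssim L^{-1}+R^{-\nu}.
\]
\end{prop}

\begin{proof}
Let $\psi=\eta_Rh$. Up to the unimodular factor $N^{2i\beta}$, which we omit, $H^{N,R}$ has coefficients $N^{-s-3/2}g(n/N)$ on the torus, where $g(\xi)=\psi(|\xi|)/|\xi|$. On the ball it has coefficients $N^{-s-1/2}\psi(n/N)\varphi(n)$. Below, $n$ ranges over the block $N$.

\emph{The torus.} The $n$th coefficient of $\cR(H^{N,R})$ is a sum over frequencies $n_j=n+m_j$, $1\le j\le p$, subject to
\[
\sum_j(-1)^{j+1}m_j=0,\qquad\sum_j(-1)^{j+1}|m_j|^2=0 .
\]
These conditions do not involve $n$. After eliminating $m_p$, the second one is the vanishing of a nondegenerate indefinite integral quadratic form in $6q$ variables. The weight is a product of the values $g((n+m_j)/N)$ and their conjugates. As a function of $m/N$, it stays in a bounded subset of $C_c^\infty$.

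We apply Theorem \ref{thm HB}. Writing the Dirac mass as a time integral identifies the singular integral with a positive multiple of $\cT(\psi)(|n|/N)/(|n|/N)$. Since $p(s+\frac32)-(6q-2)=s+\frac32$, the coefficient equals
\[
N^{-s-\frac32}\Big(\mu\,\frac{\cT(\psi)(|n|/N)}{|n|/N}+o(1)\Big),
\]
uniformly in $n$, with $\mu>0$ independent of $\psi$. Now use \eqref{Gamma}.

\emph{The ball: the limit $N\to\infty$.} For $\alpha\in\mathbb Q/\Z$, let $\varphi_\alpha$ be the mean of the periodic sequence $\varphi(n)e^{-2\pi i\alpha n^2}$. Put $u=e^{it\Delta}H^{N,R}$. Use a Farey dissection of order $2RN$. On the arc around $\alpha=a/b$, write $t=2\pi\alpha+\sigma/N^2$ and $r=y/N$. Expanding $\varphi$ in characters and using Theorem \ref{thm Weyl}, we find
\[
|u|\lesssim_{R,\varphi}N^{1/q}\,b^{-1/2}\la\sigma\ra^{-1/2}\la y\ra^{-1}.
\]
For $y\le1$ the factor $\sin(nr)/y$ is treated as part of the smooth weight. For fixed $\alpha$, Riemann sums show that $N^{-1/q}u\to\varphi_\alpha u_\psi(\sigma,y)$ locally uniformly.

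The $n$th coefficient of $\cR(H^{N,R})$ is $\frac1{2\pi}\iint e^{in^2t}\cN(u)e_n\,r^2dr\,dt$, and $|e_n|\lesssim N\la y\ra^{-1}$. Since $p\ge7$, the function $b^{-p/2}\la\sigma\ra^{-p/2}\la y\ra^{-p-1}y^2$ is summable in $\alpha$ and integrable in $(\sigma,y)$. By dominated convergence, the coefficient equals
\begin{equation}\label{coef}
N^{-s-\frac12}\big(\cT(\psi)(n/N)\,\cA\varphi(n)+o(1)\big),\qquad \cA\varphi(n)=\frac1{2\pi}\sum_\alpha\cN(\varphi_\alpha)e^{2\pi i\alpha n^2},
\end{equation}
uniformly in $n$. The series defining $\cA\varphi$ converges uniformly.

\emph{The ball: the choice of $\varphi$.} Equip periodic sequences with the mean square norm, and let
\[
\cH(\varphi)=\frac1{2\pi}\sum_\alpha|\varphi_\alpha|^{2q+2}.
\]
Apply Theorem \ref{thm sq} with $\rho=2q+2$ to $\sum_{n\le N}\varphi(n)e^{-in^2t}$, and keep only the intervals $|t-2\pi\alpha|\le N^{-2}$ for finitely many $\alpha$. Letting $N\to\infty$ gives $\cH(\varphi)\lesssim\|\varphi\|^{2q+2}$. Hence $\mu=\sup_{\|\varphi\|=1}\cH(\varphi)$ is finite and positive.

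Choose $\varphi$ with $\|\varphi\|=1$ and $\cH(\varphi)\ge\mu-L^{-2}$. For periodic $\varphi'$ with $\|\varphi'\|=1$, expand both sides of $\cH(\varphi+\theta\varphi')\le\mu\|\varphi+\theta\varphi'\|^{2q+2}$ in $\theta\in(0,1]$. By H\"older's inequality and the bound on $\cH$, we get
\[
\theta\re\la\cA\varphi-\mu\varphi,\varphi'\ra\lesssim L^{-2}+\theta^2.
\]
Taking $\theta=1/L$ shows that $\|\cA\varphi-\mu\varphi\|\lesssim1/L$. Together with \eqref{coef} and \eqref{Gamma}, this completes the proof.
\end{proof}

\section{Growth from small data}\label{sec growth}
\begin{prop}\label{prop growth}
There are constants $G_0,C_1,c>0$ such that the following holds for all $G\ge G_0$ and $\delta\in(0,1]$. There exist $T\le(G^{C_1}/\delta)^{2q}$, an integer $L$, and, for all large dyadic $K$, a solution $v=v_K$ of \eqref{NLS} on $[0,T]$ with these properties.
\begin{enumerate}
\item The datum $v(0)$ is a finite combination of the $e_n$ with $|n|\ge K$, and $\|v(0)\|_{H^s}\le\delta$. On the torus its coefficients are $O(|n|^{-s-3/2})$.
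\item On each period $[2\pi j,2\pi(j+1)]\subset[0,T]$ we have $\|v\|_{X^\infty}\le\ep_0/4$ and $\|v\|_N\le C_T(N/K)^{\nu/2}$.
\item For $N=2^lK$ with $L\le l<2L$, we have $N^s\|P_Nv(T)\|_{L^2}\ge c\,G\delta L^{-1/2}$.
\end{enumerate}
\end{prop}

\begin{proof}
In this proof $C$ denotes constants depending only on $q$. The integer $L$ will be a large power of $G$. We take $H$ from Proposition \ref{prop eigen} for this value of $L$.

\emph{Step 1: the approximate solution.} Let $\gamma=2q\mu\im\Gamma$, which is positive by Lemma \ref{lem Gamma}. For $A\in[0,1]$, the solution of $i\partial_\tau\zeta=\mu\Gamma\cN(\zeta)$ with $\zeta(0)=A$ is
\[
\zeta(\tau;A)=A\,(1-\gamma A^{2q}\tau)^{i\mu\Gamma/\gamma},\qquad |\zeta(\tau;A)|=A\,(1-\gamma A^{2q}\tau)^{-\frac1{2q}}.
\]
Let $m(\tau)=|\zeta(\tau;1)|$, and define $\tau_*<1/\gamma$ by $m(\tau_*)=G$. On $[0,\tau_*]$ we have $|\zeta|\le m$, $|\partial_A\zeta|+|\partial_\tau^2\zeta|\le G^C$, and
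\begin{equation}\label{logG}
\int_0^{\tau_*}m(\tau)^{2q}\,d\tau=\frac{2q}\gamma\ln G .
\end{equation}
For $N=2^lK$, $l\in\Z$, put $A_N=\max\big(0,\min(1,\,l/L,\,3-l/L)\big)$ and $\zeta_N(\tau)=\zeta(\tau;A_N)$. Define
\[
f(\tau)=\ep\sum_N\zeta_N(\tau)P_NH,\qquad \ep=c_1\delta L^{-1/2}.
\]
If $c_1$ is small and $K$ is large, then $v(0)=f(0)$ satisfies (1). Moreover $\|f(\tau)\|_B\lesssim\ep m(\tau)$.

\emph{Step 2: the error in the resonant equation.} We claim that, for $K$ large,
\begin{equation}\label{defect}
\|i\ep^{2q}\partial_\tau f-\cR(f)\|_B\le\ep^pG^CL^{-1/2}\qquad\text{on }[0,\tau_*].
\end{equation}
Fix a block $N$, and choose $R$ dyadic with $R^\nu\sim L$. We compare $f$ with $\ep\zeta_NH^{N,R}$. Both functions have $B$ norm $O(\ep G)$, and both contain only blocks $N'\gtrsim K/R$, since $\zeta_N=0$ for $N\le K$. On blocks $N'\in[4N/R,NR/4]$, their difference has $B$ norm at most $\ep G^CL^{-1}\ln R$. By Corollary \ref{cor nl}(a) and (c),
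\[
N^s\big\|P_N\big(\cR(f)-\cN(\ep\zeta_N)\cR(H^{N,R})\big)\big\|_{L^2}\le\ep^pG^C\Big(\frac{\ln R}L+R^{-\nu}+(K/R)^{-\nu}\Big).
\]
If $\zeta_N\ne0$, then $N>K$. For $K$ large, Proposition \ref{prop eigen} then allows us to replace $\cR(H^{N,R})$ by $\mu\Gamma H$, at the cost $\ep^pG^C/L$. The equation for $\zeta_N$ now gives \eqref{defect}.

\emph{Step 3: iteration over periods.} Let $\tau_j=2\pi j\ep^{2q}$ and $f_j=f(\tau_j)$. Let $J$ be the largest integer with $\tau_J\le\tau_*$, and set $T=2\pi J$. Since $\ep^{2q}\le L^{-1/2}$, Taylor's formula and \eqref{defect} give
\[
\|f_{j+1}-f_j+2\pi i\,\cR(f_j)\|_B\le\ep^pG^CL^{-1/2}\qquad(j<J).
\]
Let $v$ be the solution with datum $f_0$, and let $d_j=\|v(2\pi j)-f_j\|_B$. Suppose that $d_j\le\ep$. Then $\|v(2\pi j)\|_B\lesssim\ep m(\tau_j)\le\ep G$, which is at most $\ep_0/8$ if $L\ge G^4$ and $G_0$ is large. So $v$ extends over the next period. By \eqref{period} and \eqref{RLip},
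\[
d_{j+1}\le\big(1+C\ep^{2q}m(\tau_j)^{2q}\big)d_j+\ep^pG^CL^{-1/2}.
\]
The function $m$ is increasing, so \eqref{logG} bounds the product of the amplification factors by $G^C$. Also $J\lesssim\ep^{-2q}$ and $d_0=0$. Therefore $d_{j+1}\le\ep G^{C_2}L^{-1/2}$, where $C_2\ge1$ depends only on $q$.

We take $L=\lceil G^{2C_2+2}\rceil$. By induction, $d_j\le\ep$ for all $j\le J$, and $T\lesssim\ep^{-2q}$ obeys the stated bound. Property (2) follows from Proposition \ref{prop LWP}(3), with \eqref{weight} applied $J$ times.

Finally, $\tau_*-\tau_J\le2\pi\ep^{2q}\ll G^{-2q}$, so $m(\tau_J)\ge G/2$. On the blocks in (3) we have $A_N=1$, and thus $N^s\|P_Nf_J\|_{L^2}\gtrsim\ep G$. Since $d_J\le\ep$, property (3) follows for $G_0$ large.
\end{proof}

\section{Instability of every solution and generic growth}\label{sec generic}
\subsection{Adding a background}
\begin{prop}\label{prop super}
Fix $G,\delta$, and let $T$ and $v_K$ be as in Proposition \ref{prop growth}. Let $U$ be a solution on $[0,T]$, and let $\varrho>0$. For all large $K$, the solution $u$ with datum $U(0)+v_K(0)$ exists on $[0,T]$, and for some $\theta\in\R$,
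\[
\|u(T)-U(T)-e^{-i\theta}v_K(T)\|_B\lesssim_{U,T}\varrho .
\]
\end{prop}

\begin{proof}
We may assume that $\varrho$ is small in terms of $U$ and $T$. Space-time norms are taken on subintervals of a period. Constants in $O(\varrho)$ depend only on $U$ and $T$, and $o(1)$ refers to $K\to\infty$ with $\varrho$ fixed. Write $v=v_K$. By Proposition \ref{prop growth}(2), for each fixed $a\in(0,1)$,
\begin{equation}\label{low}
\|P_{\le K^a}v\|_{X^\infty}=o(1).
\end{equation}

\emph{Step 1: reduction to a linear term.} Choose $M$ so that $U_0=P_{\le M}U$ satisfies $\|U-U_0\|_{X^\infty}\le\varrho$. Set
\[
V=(q+1)|U_0|^{2q},\qquad W=q|U_0|^{2q-2}U_0^2 .
\]
On the torus, $V$ and $W$ are trigonometric polynomials. On the ball, they are smooth even functions of $r\in[-\pi,\pi]$ that vanish to order $2q$ at $\pm\pi$, and we expand them in Fourier series in $r$. In both cases, if $V_m(t)$ and $W_m(t)$ denote the Fourier coefficients, then
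\[
Vg=\sum_mV_mS_mg,\qquad W\bar g=\sum_mW_m\overline{S_{-m}g}.
\]
The coefficients are absolutely continuous in $t$, and $\sum_m\la m\ra^2\sup_t(|V_m|+|W_m|)<\infty$. The norm of $S_m$ on $B$ is $O(\la m\ra^s)$.

The coefficient $V_0$ is real. Put $\theta(t)=\int_0^tV_0$ and $\tilde v=e^{-i\theta}v$, so that $\cD\tilde v=\cN(\tilde v)+V_0\tilde v$.

Expand $\cN(U+\tilde v)-\cN(U)-\cN(\tilde v)$ into products. Those containing $U-U_0$ are $O(\varrho)$ in $Y^\infty$. Those containing $U_0$ and at least two factors $\tilde v$ are $o(1)$, by \eqref{low} and Corollary \ref{cor nl}(b). The remaining terms add up to $V\tilde v+W\bar{\tilde v}$. Hence, for some $m_0$ independent of $K$,
\begin{equation}\label{lin}
\cN(U+\tilde v)-\cD(U+\tilde v)=\sum_{0<|m|\le m_0}V_mS_m\tilde v+\sum_{|m|\le m_0}W_m\overline{S_{-m}\tilde v}+O(\varrho)+o(1)
\end{equation}
in $Y^\infty$.

\emph{Step 2: few frequencies resonate with the background.} Call $n$ good if it lies in a block $N\ge\sqrt K$ and
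\[
\big||n+m|^2-|n|^2\big|\ge|n|^{1/2}\qquad\text{for all }0<|m|\le m_0 .
\]
Let $\Pi$ be the projection on the good frequencies. We claim that
\begin{equation}\label{bad}
\sup_{t\le T}\|(1-\Pi)v(t)\|_B=o(1).
\end{equation}
The blocks $N<\sqrt K$ are covered by \eqref{low}. On the ball, all other frequencies are good when $K$ is large.

On the torus, a block $N\ge\sqrt K$ contains $O_{m_0}(N^{5/2})$ frequencies that are not good. We estimate $(1-\Pi)P_Nv$ by Duhamel's formula. The datum contributes $O_{m_0}(N^{-1/4})$ to the $B$ norm, by Proposition \ref{prop growth}(1). By \eqref{low} and Corollary \ref{cor nl}(c), the products with some $N_j\notin[N/R,RN]$ contribute $O_T(R^{-\nu})+o(1)$, uniformly in $N$.

For each of the remaining products, every Fourier coefficient has $L^1_t$ norm at most
\[
\prod_j\|P_{N_j}v\|_{L^p_{t,x}}\lesssim_{R,T}N^{p(\frac32-s)-5}=N^{-s-\frac32},
\]
by Theorem \ref{thm Str}. These products therefore contribute $O_{R,T,m_0}(N^{-1/4})$. Letting $K\to\infty$ and then $R\to\infty$ proves \eqref{bad}.

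\emph{Step 3: a corrector.} Let $Q_m$ and $Q_m'$ be the multipliers that vanish outside the good frequencies, and whose symbols at a good frequency $n$ are
\[
\big(|n|^2-|n+m|^2\big)^{-1}\qquad\text{and}\qquad-\big(|n|^2+|n-m|^2\big)^{-1},
\]
respectively. These symbols are $O(K^{-1/4})$. Define
\[
Z=\sum_{0<|m|\le m_0}V_mS_mQ_m\tilde v+\sum_{|m|\le m_0}W_m\overline{S_{-m}Q_m'\tilde v}.
\]
Then $\sup_t\|Z\|_B=o(1)$. When we compute $\cD Z$, the oscillating phases cancel the symbols. This produces the two sums in \eqref{lin} with $\Pi\tilde v$ in place of $\tilde v$. All the other terms contain $\partial_tV_m$, $\partial_tW_m$ or $\cD\tilde v$ together with a factor $Q_m$ or $Q'_m$, so they are $o(1)$ in $Y^\infty$.

Moreover, $Z$ is a finite sum of terms, each of which is a bounded function of $t$ times a shift of a function with $X^\infty$ norm $o(1)$, or the conjugate of such a term. By the last sentence of Proposition \ref{prop multi}, products with a factor $Z$ obey the same estimates as if $Z$ were $o(1)$ in $X^\infty$. Combining this with \eqref{lin} and \eqref{bad}, we see that $u_{app}=U+\tilde v+Z$ satisfies
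\[
\|\cD u_{app}-\cN(u_{app})\|_{Y^\infty}=O(\varrho)+o(1).
\]

\emph{Step 4: stability.} Choose $M_*$, depending only on $U$, such that $\|P_{>M_*}U\|_{X^\infty}\le\ep_0/4$. Let $e=u-u_{app}$, so that $\|e(0)\|_B=o(1)$. Divide $[0,T]$ into short intervals $I=[t_I,t_I']$, whose length depends only on $U$.

If $\|e(t_I)\|_B$ is small, Proposition \ref{prop LWP}(1) shows that $u$ exists on $I$. The proof of \eqref{contr} applies to $u_{app}$ and $u_{app}+e$ as long as $\|e\|_{X^\infty}\le\ep_0$. Indeed, $\tilde v$ is a unimodular function of $t$ times a function of $X^\infty$ norm at most $\ep_0/4$, and $Z$ was treated in Step 3. By \eqref{Duh} and a continuity argument,
\[
\|e\|_{X^\infty(I)}\le2\|e(t_I)\|_B+O(\varrho)+o(1).
\]
The number of intervals depends only on $U$ and $T$. Iterating this bound proves the proposition, with $\theta=\theta(T)$.
\end{proof}

\subsection{Proofs of the main results}
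\begin{proof}[Proof of Theorem \ref{thm2}]
Apply Proposition \ref{prop growth} with $G$ replaced by $G'=\max(G_0,2G/c)$, and take $f=v_K(0)$. Since $G\ge2$, we have $T\le(G^{C_0}/\delta)^{2q}$ for a suitable $C_0$.

Choose $\varrho$ so small that the error in Proposition \ref{prop super} is at most $\frac12G\delta L^{-1/2}$. Then take $K$ so large that $N^s\|P_NU(T)\|_{L^2}\le\frac12G\delta L^{-1/2}$ for all $N\ge K$. On each of the $L$ blocks in Proposition \ref{prop growth}(3), both $N^s\|P_Nu(T)\|_{L^2}$ and $N^s\|P_N(u-U)(T)\|_{L^2}$ are at least $G\delta L^{-1/2}$. Summing the squares gives the two lower bounds.

For $\sigma<s$ we have $\|f\|_{H^\sigma}\lesssim K^{\sigma-s}$, which tends to $0$ as $K\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $\kappa=1/(4qC_0)$. For each integer $m\ge1$, let $F_m$ be the set of data with $T^*=\infty$ and
\[
\|u(t)\|_{H^s}\le m(1+t)^\kappa\qquad\text{for all }t\ge0.
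\]
We show that $F_m$ is nowhere dense. Take $U(0)\in F_m$ and $\delta\in(0,1]$. Choose $G$ so large that
\[
G\delta>m\big(1+(G^{C_0}/\delta)^{2q}\big)^\kappa,
\]
which is possible because the right side is $O(G^{1/2})$. Theorem \ref{thm2} provides a datum within distance $\delta$ of $U(0)$ whose solution exists on $[0,T]$ and satisfies $\|u(T)\|_{H^s}>m(1+T)^\kappa$. By Proposition \ref{prop LWP}(2), the same holds for all data in a neighborhood of it. This neighborhood does not meet $F_m$.

Hence $\mathcal G=H^s\setminus\bigcup_mF_m$ is residual. If $u_0\in\mathcal G$ and $T^*(u_0)=\infty$, then $(1+t)^{-\kappa}\|u(t)\|_{H^s}$ is unbounded. It is bounded on compact time intervals, so its upper limit as $t\to\infty$ is infinite.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The sets $\{T^*\le m\}$ are closed, by Proposition \ref{prop LWP}(2). If one of them has an interior point in $O$, we are in the first case. Otherwise their union is meagre in $O$, and we remove it from $\mathcal G\cap O$.
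\end{proof}

\appendix
\section{Some standard results}\label{app A}
\begin{thm}[Strichartz estimates, \cite{BD,KV}]\label{thm Str}
For $\rho>10/3$,
\[
\|e^{it\Delta}P_{\le N}f\|_{L^\rho([0,2\pi]\times\T^3)}\lesssim_\rho N^{\frac32-\frac5\rho}\|f\|_{L^2}.
\]
\end{thm}

\begin{thm}[Bourgain \cite{B89}]\label{thm sq}
For $\rho>4$,
\[
\Big\|\sum_{1\le n\le N}c_ne^{in^2t}\Big\|_{L^\rho(0,2\pi)}\lesssim_\rho N^{\frac12-\frac2\rho}\Big(\sum|c_n|^2\Big)^{1/2}.
\]
\end{thm}

We also use the following inequality \cite{MV}. If the real numbers $\lambda_n$ are separated by at least $\Lambda$, then for every interval $J$,
\begin{equation}\label{MV}
\int_J\Big|\sum c_ne^{i\lambda_nt}\Big|^2dt\lesssim(|J|+\Lambda^{-1})\sum|c_n|^2 .
\end{equation}

\begin{thm}[Weyl bound, {\cite[Lemma 3.18]{B93}}]\label{thm Weyl}
Let $\chi\in C^2(\R)$ be supported in $[-1,1]$. If $\gcd(a,b)=1$, $1\le b\le N$ and $|t-a/b|\le1/(bN)$, then uniformly in $x$,
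\[
\Big|\sum_n\chi(n/N)e^{2\pi i(nx+n^2t)}\Big|\lesssim\frac{N\|\chi\|_{C^2}}{\sqrt b\,(1+N|t-a/b|^{1/2})}.
\]
\end{thm}

\begin{thm}[{\cite{HB}, in the form of \cite[Theorem 1.3 and Proposition 1.5]{DKMV}}]\label{thm HB}
Let $F$ be a nondegenerate indefinite integral quadratic form in $D\ge5$ variables. There is $\mathfrak S>0$ such that, as $N\to\infty$,
\[
\sum_{z\in\Z^D,\ F(z)=0}w(z/N)=N^{D-2}\Big(\mathfrak S\int_{\{F=0\}}\frac{w\,dS}{|\nabla F|}+o(1)\Big),
\]
uniformly for $w$ in bounded subsets of $C_c^\infty(\R^D)$.
\end{thm}

\section{Proof of Lemma \ref{lem Gamma}}\label{app B}
In this appendix constants are independent of $\beta$, and $\beta\to\infty$. We use the variable $\lambda=k^2$ and write $\fj(y)=\sin y/y$. Up to a positive constant, which we ignore,
\[
u_\psi(t,r)=\int\psi(\sqrt\lambda)\,e^{-i\lambda t}\,\fj(\sqrt\lambda\,r)\,d\lambda,\qquad h(\sqrt\lambda)=\lambda^{\frac1{2q}-1+i\beta}.
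\]
Fix a nonzero function $\chi\ge0$ in $C_c^\infty(1,4)$. Let $v$ be the free wave with profile $\chi(k^2)h(k)$. Let $u=u_{\eta_Rh}$, where $R$ is dyadic and comparable to a large fixed power of $\beta$. By \eqref{Gamma},
\[
\Gamma\int\chi(k^2)|h(k)|^2dk=\mathcal I+O(\beta^{-q-2}),\qquad \mathcal I=\int_\R\int_0^\infty\cN(u)\bar v\,r^2\,dr\,dt .
\]
It suffices to prove that $\im\mathcal I=(c+o(1))\beta^{-q-1}$ with $c>0$.

\emph{Step 1: pointwise bounds.} Decompose $u=\sum_lu_l$ dyadically, where
\[
u_l(t,r)=2^{l/q}4^{il\beta}\,w(4^lt,2^lr),\qquad w(t,r)=\int a(\lambda)e^{i(\beta\ln\lambda-\lambda t)}\fj(\sqrt\lambda\,r)\,d\lambda,
\]
and $a$ is a fixed smooth function supported in $[1/4,4]$. The function $v$ has the same form as $w$.

For $r\ge1$ we expand $\fj$ into exponentials, which gives the phases $\Phi=\beta\ln\lambda-\lambda t\pm\sqrt\lambda\,r$ and a factor $1/r$. For $r\le1$ we treat $\fj$ as an amplitude. We call a quantity negligible if it is $O_A((\beta+|t|+r)^{-A})$ for every $A$. For a large constant $C_*$, the following hold for both $w$ and $v$.
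\begin{enumerate}
\item[(i)] They are negligible if $|t|\ge C_*(\beta+r)$, and also if $r\le\beta/C_*$ and $t\le\beta/C_*$.
\item[(ii)] They are $O(\beta^{-1/2}\la r\ra^{-1})$ if $r\le\beta/C_*$.
\item[(iii)] They are $O(r^{-4/3})$ if $r\gtrsim\beta$.
\end{enumerate}
Statement (i) follows by integration by parts. Statements (ii) and (iii) follow from van der Corput's lemma: in case (ii) we have $|\Phi''|\gtrsim\beta$, and in general $|2\Phi''+\lambda\Phi'''|\gtrsim r$. Since $|u|\lesssim\beta^{O(1)}$, regions where $v$ is negligible can be discarded.

If $r\le\beta/C_*$, then by (i) we may assume $\beta/C_*\le t\le2C_*\beta$. Again by (i), the sum of the $u_l$ with $|l|>l_1$ is negligible there, for a large constant $l_1$. Put $c_*=2^{-l_1}/C_*$. For $r\le c_*\beta$ and $t$ in this range, (ii) gives $|u|+|v|\lesssim\beta^{-1/2}\la r\ra^{-1}$.

\emph{Step 2: the region $r\ge c_*\beta$.} Write $u=u_-+u_+$, where $u_-=\sum_{l\le-l_0}u_l$. Choose the constant $l_0$ so large that the time frequencies of $\cN(u_-)$ lie in $(-1,1)$. Then $\int\cN(u_-)\bar v\,dt=0$ for every $r$. So we may replace $\cN(u)$ by $\cN(u)-\cN(u_-)$, and then restrict to $|t|\lesssim r$.

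By (iii), $|u_+|+|v|\lesssim r^{-4/3}$. For $l\le-l_0$, statement (i) shows that $w(4^lt,2^lr)=O_A(\beta^{-A})$ unless $2^lr\gtrsim\beta$. Summing (iii) over the remaining $l$ gives $|u_-|\lesssim\beta^{-4/3}(\beta/r)^{1/q}$. The same bound holds for $u_+$. The contribution of this region is therefore
\[
\lesssim\int_{c_*\beta}^\infty\beta^{-\frac{8q}3}\Big(\frac\beta r\Big)^2r^{-\frac83}\,r^3\,dr\lesssim\beta^{\frac43-\frac{8q}3}\le\beta^{-q-2}.
\]

\emph{Step 3: the region $\beta^{1/4}\le r\le c_*\beta$.} By Step 1, its contribution is
\[
\lesssim\beta\cdot\beta^{-q-1}\int_{\beta^{1/4}}^\infty r^{-2q}\,dr\lesssim\beta^{-q-\frac54}.
\]

\emph{Step 4: the region $r\le\beta^{1/4}$.} Here $t\sim\beta$. From now on $\lambda=\beta/t$ denotes the stationary point. We substitute $\lambda e^x$ for the integration variable, so that the phase becomes $\beta(x-e^x)$ plus a constant. For $g$ smooth and supported in a fixed compact set, the stationary phase expansion \cite[Theorem 7.7.5]{Hor} reads
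\[
\int g(x)e^{i\beta(x-e^x+1)}dx=\Big(\frac{2\pi}{i\beta}\Big)^{1/2}\Big[g-\frac i{2\beta}\Big(g''-g'+\frac g6\Big)\Big]_{x=0}+O\big(\beta^{-5/2}\|g\|_{C^6}\big).
\]
Set
\[
b(\lambda,r)=\lambda^{\frac1{2q}}\fj(\sqrt\lambda\,r),\qquad \mathcal L=\lambda^2\partial_\lambda^2+\tfrac16 .
\]
The function $b$ is real, and $|\partial_\lambda^kb|\lesssim\la r\ra^{k-1}$. For $l_1$ large, the cutoff in $\sum_{|l|\le l_1}u_l$ equals $1$ near the stationary point. Thus, up to a common unimodular factor,
\begin{align*}
u&=\sqrt{2\pi/\beta}\,\Big(b-\frac i{2\beta}\mathcal Lb+O(\beta^{-2}\la r\ra^5)\Big),\\
v&=\sqrt{2\pi/\beta}\,\Big(\chi b-\frac i{2\beta}\mathcal L(\chi b)+O(\beta^{-2}\la r\ra^5)\Big).
\end{align*}
Since $\la r\ra^6\le\beta^2$, it follows that
\[
\im\big(\cN(u)\bar v\big)=\Big(\frac{2\pi}\beta\Big)^{q+1}\Big[\frac{\lambda^2}{2\beta}\,b^{2q}\big(\chi''b^2+2\chi'b\,\partial_\lambda b\big)+O\big(\beta^{-2}\la r\ra^{4-2q}\big)\Big].
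\]
Because $q\ge3$, the error term contributes $O(\beta^{-q-7/4})$ to $\mathcal I$. The integral of the main term may be extended to all $r>0$ with an error $o(\beta^{-q-1})$. By scaling,
\[
E(\lambda):=\int_0^\infty b^{2q+2}r^2\,dr=E_0\,\lambda^{\frac1q-\frac12}=E_0\,\lambda^{1-s},\qquad E_0>0 .
\]
Using $|dt|=\beta\lambda^{-2}d\lambda$ and integrating by parts, we conclude that
\begin{align*}
\Big(\frac\beta{2\pi}\Big)^{q+1}\im\mathcal I&=\frac12\int\Big(\chi''E+\frac{\chi'E'}{q+1}\Big)d\lambda+o(1)\\
&=\frac{qE_0}{2(q+1)}\,s(s-1)\int\chi(\lambda)\lambda^{-1-s}\,d\lambda+o(1).
\end{align*}
The constant is positive because $s>1$. This proves the lemma.\qed

\end{document}
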